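# Systolic freedom with arbitrary coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** I. Babenko and M. Katz showed that, on large classes of manifolds, the volume does not bound the product of two systoles of complementary dimensions. Later work removed their restrictions on the manifold. With torsion coefficients the problem remained open, even for $\mathbf RP^3$ and $\mathbf CP^2$. We solve it for all closed manifolds and finite polyhedra of dimension $n\ge3$, and for all coefficients, constant or twisted. The systoles of dimensions $2,\dots,n-1$ can be made arbitrarily large simultaneously, at an arbitrarily small cost in volume and without decreasing the 1-systole. Our lower bounds come from linear codes over the integers instead of calibration.

## 1. Introduction

On every closed manifold $X$ of dimension $n\ge 3$ we construct metrics of bounded volume with two properties. Noncontractible loops have length at least 1, and nonbounding cycles of dimensions $2,\dots,n-1$ are as large as we please. The cycles may be nonorientable, and their classes may be torsion.

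Let $A$ be a local system of abelian groups on $X$. We set
$$\mathrm{sys}_k(g;A)=\inf\sum_l \mathrm{vol}_k(\sigma_l),\tag{1.1}$$
where the infimum is over nonbounding Lipschitz singular $k$-cycles $\sum_l a_l\sigma_l$ with nonzero coefficients $a_l$ in $A$. An empty infimum is $\infty$. Multiplicities are ignored in (1.1), so our lower bounds also apply to the usual integer systole of M. Berger [8]. The length of a shortest noncontractible loop is denoted $\pi\mathrm{sys}_1(g)$.

**1.1 Known constraints.** M. Gromov [16] proved that essential manifolds satisfy
$$\pi\mathrm{sys}_1(g)^n\le \mathrm{Const}_n\,\mathrm{vol}(g).\tag{1.2}$$
There are also inequalities for the *stable* systoles of higher dimensions [16]. For the ordinary systoles they can fail. One calls $X$ *$(k,n-k)$-free* if the ratio $\mathrm{vol}/(\mathrm{sys}_k\,\mathrm{sys}_{n-k})$ has infimum zero.

**1.2 Freedom over the integers.** Starting from an example of Gromov on $S^1\times S^3$, Babenko and Katz [5] proved the $(1,n-1)$-freedom of orientable manifolds. For $2\le k<n/2$ they needed hypotheses on the fundamental group, or on the connectivity and on $k$ modulo 4. Babenko [3] then treated arbitrary polyhedra.

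Katz and A. Suciu [18], continuing [6], showed that for each $2\le k<n$ the volume does not bound the $k$-systole taken modulo torsion. Katz [17] handled two adjacent pairs of complementary dimensions at once, under topological hypotheses. He asked whether several systoles of dimension at most $n/2$ can be large simultaneously at unit volume ([17], Question 2.4). All these constructions ultimately rest on integrating closed forms, which do not detect torsion.

**1.3 Torsion coefficients.** M. Freedman [12] proved freedom modulo 2 for $S^1\times S^2$ and $S^2\times S^2$, and L. Chen [9] treated $\mathbf RP^3\#\mathbf RP^3$. Examples with strong quantitative bounds, on manifolds of varying topology, appear in [13] and [14]. To our knowledge the following questions have remained open.

* Is $\mathbf RP^3$ $(1,2)$-free modulo 2 ([7], p. 622; see [18], section 2)?
* Does $\mathbf CP^2$ carry metrics of arbitrarily small volume in which every surface of area at most 1, orientable or not, is nullhomotopic ([12], end of section 2)?
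* Does the theorem of Katz and Suciu hold modulo 2 for every manifold ([18], section 7)?

We answer these three questions, and that of [17], affirmatively.

**1.4 Statement of results.** Let $\mathcal H^k$ denote $k$-dimensional Hausdorff measure. In the three theorems, $X$ is a closed connected smooth manifold, or a finite connected polyhedron, of dimension $n\ge3$. Metrics are smooth in the first case and piecewise smooth in the second.

**Theorem 1.** *For every metric $g_0$ on $X$ and all $\epsilon,L>0$, there is a metric $g$ with the following properties.*

*(i) $\mathrm{vol}(g)\le\mathrm{vol}(g_0)+\epsilon$.*

*(ii) Every loop of $g$-length $\ell\le L$ is freely homotopic to a loop of $g_0$-length at most $\ell$.*

*(iii) Let $2\le k\le n-1$, and let $S\subset X$ be compact with $\mathcal H^k(S)<L$. Then $H_k(S;A)\to H_k(X;A)$ is zero for every local system $A$. In particular, $\mathrm{sys}_k(g;A)\ge L$.*

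*(iv) For such an $S$, if $k\geq 3$, every map of a finite $k$-complex into $S$ is homotopic in $X$ to a map into the $(k-1)$-skeleton. If $k=2$ and $X$ is simply connected, every such map is nullhomotopic in $X$.*

Thus the infimum of the volumes of metrics with $\pi\mathrm{sys}_1\ge1$ does not change if we also require all the systoles in (iii) to be at least $L$. In this sense the volume bound is optimal.

**Theorem 2.** *There is a single sequence of metrics $g_m$ on $X$ such that*
$$\frac{\mathrm{vol}(g_m)}{\mathrm{sys}_{k_1}(g_m;A_1)\cdots\mathrm{sys}_{k_d}(g_m;A_d)}\longrightarrow0$$
*for all local systems $A_l$ and all partitions $n=k_1+\dots+k_d$ with $d\ge2$, other than $1+\dots+1$. In particular, $X$ is $(k,n-k)$-free for all $1\le k\le n-1$ and all coefficients.*

The partition $1+\dots+1$ has to be excluded, by (1.2) applied to $\mathbf RP^n$.

**Theorem 3.** *$X$ admits metrics of arbitrarily small volume with $\mathrm{sys}_k(g;A)\ge1$ for all $2\le k\le n-1$ and all $A$.*

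**1.5 The construction.** Fix $k$. One cohomology class $u_k$ detects all nonbounding $k$-cycles. We view it as a section of a bundle of Eilenberg–MacLane spaces over $X$. We replace it by $u_k\otimes v$, where $v$ lies in a large abelian group $V$.

The new section is homologous to the zero section plus many small pieces, each involving only a few elements of $V$. These elements are chosen so that any small collection of them is annihilated by a homomorphism sending $v$ to 1. A set on which $u_k$ is nonzero must therefore have substantial measure in many pieces.

With $N$ pieces whose fibres have size $\rho$, such a set has measure at least about $N\rho^k$, up to logarithms. Pieces lying over complexes of dimension less than $n-k$ have total volume about $N\rho^{k+1}$, which is negligible in comparison. The other pieces would have volume about $N\rho^k$. We make them thin by assembling them along a graph of large girth. Finally we pull the metric back to $X$.

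**1.6 Origin of the tools.** Pulling back metrics after attaching cells of dimension less than $n$ is the method of [2], [5], [6], [18]. Its combination with Hopf's degree argument is described in [4]. Gluing thin copies of a cycle along a graph of large girth is an idea of Babenko and F. Balacheff [4]. We combine it with parity checks in the manner of R. Gallager [15]. Lemma 3.1 is a variant of A. Shamir's secret sharing [19] and of its integer version due to R. Cramer and S. Fehr [10]. Multiplying shares, as we do there, is a standard device of multiparty computation. Codes were used to build free manifolds, in a different way, in [13].

Section 2 contains the geometric lemmas and section 3 the codes. The two kinds of pieces are built in sections 4 and 5. The theorems are proved in section 6.

## 2. Small sets, radial projection, and girth

From now on $X$ is a finite connected simplicial complex of dimension $n\geq3$, with universal cover $\tilde X$ and fundamental group $\pi$. Local systems are $\pi$-modules. They are pulled back without comment to spaces mapping to $X$.

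A *metric* on a complex is a compatible family of Riemannian metrics on the simplices of a subdivision. Hausdorff measure is computed one open simplex at a time. In the metric $g_{st}$ all simplices are regular with unit edges. A piecewise smooth map is *short* if it does not lengthen tangent vectors. Short maps do not increase $\mathcal H^j$.

We use singular cohomology, and often the following fact.

(2.1) *If $T'$ is obtained from $T$ by attaching cells of dimension less than $j$, then $H^j(T')\to H^j(T)$ is injective for all local coefficients.*

The first lemma is the deformation theorem of Federer and Fleming [11], stated for sets.

**Lemma 2.1.** *There is $C=C(n)\ge1$ with the following property. Let $Z$ be a finite complex of dimension at most $n$ with the metric $\rho^2g_{st}$, and let $Z'$ be a subcomplex. Let $1\le j\le n$, and let $S\subset Z$ be compact with $m=\mathcal H^j(S\setminus Z')<\infty$. Then the inclusion of $S$ is homotopic to a map $F$ which fixes $S\cap Z'$, keeps each point in every closed simplex containing it, and satisfies:*

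*(a) $\mathcal H^j(F(S\setminus Z'))\le Cm$;*

*(b) $F(S)$ lies in the union of $Z'$, the skeleton $Z^{(j-1)}$, and at most $C\rho^{-j}m$ simplices of dimension $j$.*

*Proof.* We may take $\rho=1$. Treat the simplices $\sigma\not\subset Z'$ of dimension $d>j$ in order of decreasing dimension. Let $T$ be the part of the current image in the interior of $\sigma$. Let $a\notin T$ lie in the concentric simplex of half the size. Radial projection from $a$ to $\partial\sigma$ sends $T$ to a set of measure at most
$$\mathrm{const}\int_T|x-a|^{-j}\,d\mathcal H^j(x).$$
Since $j<d$, the average of this over $a$ is at most $\mathrm{const}\cdot\mathcal H^j(T)$. Project from a point $a$ satisfying this bound.

Finally, in each $j$-simplex outside $Z'$ which is not entirely covered, project from an omitted interior point. This gives (a), and the measure bound limits the number of covered $j$-simplices. ∎

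The letter $C$ is reserved for this constant.

For $2\le j\le n-1$ put $M_j=C_j(\tilde X)/\partial C_{j+1}(\tilde X)$. The quotient map is an equivariant cocycle, and defines a class
$$u_j\in H^j(X;M_j).$$
For any $A$, the group of coinvariants $(A\otimes M_j)_\pi$ is the group of $j$-chains with coefficients in $A$ modulo boundaries. Evaluation of $u_j$ is the inclusion of $H_j(X;A)$ into this group. Hence
$$u_j|_S=0\quad\Longrightarrow\quad H_j(S;A)\to H_j(X;A)\text{ is zero for all }A.\tag{2.2}$$

**Definition.** Let $Y$ be a complex with a metric. A map $f:Y\to X$ is *$L$-large* if

* loops of length at most $L$ have contractible images, and
* for $2\le j\le n-1$, the class $f^*u_j$ vanishes on every compact $S$ with $\mathcal H^j(S)<L$.

Precomposition with a short map preserves this property. By Lemma 2.1, the identity of $(X,R^2g_{st})$ is $L$-large for large $R$.

We need a similar estimate for complexes with very thin cells. Let $\Delta$ be the simplex with vertices $0,\dots,i$, where $1\le i\le n$. A *coloured complex* is a finite complex with a simplicial map to $\partial\Delta$ which is injective on each simplex.

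Let $G$ be a finite graph of girth at least $\gamma\ge1$. Suppose each node $w$ carries a coloured complex $Q_w$. Suppose each end of an edge at $w$ carries a colour-preserving simplicial embedding $\partial\Delta\to Q_w$. Form $Q$ from the disjoint union of the $Q_w$ by attaching a *neck* $\partial\Delta\times[0,1/\gamma]$ for each edge. Let $g_Q$ be the standard metric on each $Q_w$ and the product metric on each neck.

**Lemma 2.2.** *There is $c=c(n)>0$ with the following property. If $1\le j\le n$ and $S\subset Q$ is compact with $\mathcal H^j(S)<c$, then the inclusion of $S$ factors up to homotopy through a complex of dimension at most $j-1$.*

*Proof.* Give the edges of $G$ length $1/\gamma$, so that every circuit has length at least 1. There are natural short maps $\kappa:Q\to\Delta$ and $\tau:Q\to G$. Let $x_0,\dots,x_i$ be the barycentric coordinates of $\kappa$. For $a\in(0,\frac1{i+1})^{i+1}$ and $J\subset\{0,\dots,i\}$, put
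$$S_J=S\cap\{x_l=a_l\text{ for all }l\in J\}.$$

If $|J|=j$, the image $x_J(S)\subset\mathbf R^j$ has measure at most $\mathrm{const}\cdot c$. If $|J|=j-1$, the same holds for $(x_J,\tau)(S)\subset\mathbf R^{j-1}\times G$. The constants depend only on $n$. For small $c$, Fubini's theorem therefore provides $a$ such that

* $S_J$ is empty whenever $|J|=j$;
* $\tau(S_J)$ has length less than 1 whenever $|J|=j-1$.

In the second case the compact set $\tau(S_J)$ has a closed neighbourhood $U_J$ which is a finite forest.

Now replace the equations $x_l=a_l$ by $a_l\le x_l\le a_l+\eta$, where $a_l+\eta<\frac1{i+1}$. By compactness, for small $\eta>0$ the enlarged sets are still empty, respectively still mapped into $U_J$. Put
$$y_l=\min\bigl(1,\max(0,(x_l-a_l)/\eta)\bigr).$$
Then $\max_l y_l=1$, and the map $x\mapsto y/\sum y_l$ preserves every face of $\Delta$. Apply it to each simplex of each $Q_w$ and to the first factor of each neck. We obtain a map $\Psi:Q\to Q$, homotopic to the identity, with $\tau\Psi=\tau$.

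Radial projection identifies $\Delta$ with the cubical complex $\{y\in[0,1]^{i+1}:\max y_l=1\}$. The $\kappa$-preimage of an open cube in $\partial\Delta$ is the product of that cube with a graph. This graph maps to $G$ bijectively on edges, so the preimage in it of a forest is a forest.

The set $\Psi(S)$ lies over the cubes of dimension at most $j-1$. Over an open $(j-1)$-cube with free coordinates $J$, it lies in $\tau^{-1}(U_J)$. Let $E_0$ be the preimage of the cubes of dimension at most $j-2$, so that $\dim E_0\le j-1$. Then $\Psi(S)$ lies in a space obtained from $E_0$ by attaching products $[0,1]^{j-1}\times T$ along $\partial[0,1]^{j-1}\times T$, where the $T$ are trees. This space deformation retracts onto the union of $E_0$ and one $(j-1)$-cube for each tree. ∎

## 3. Two codes over the integers

Let $V$ be a finitely generated abelian group with a distinguished element $v$. A family of elements of $V$ is *blind* if it is annihilated by some homomorphism $\lambda:V\to\mathbf Z$ with $\lambda(v)=1$.

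**Lemma 3.1.** *Let $r\ge1$ and let $s$ be a large prime. Put*
$$N=\frac{2^s-2}{s},\qquad t=\left\lfloor\frac{N-1}{r(s+1)}\right\rfloor.$$
*There are a pair $(V,v)$ and subgroups $E_1,\dots,E_N\subset V$ such that:*

*(a) the union of any $t$ of the $E_\beta$ is blind;*

*(b) $v^{\otimes r}$ is a sum of at most $N(s+1)^r$ pure tensors, each having all its factors in a single $E_\beta$.*

*Proof.* Over $\mathbf F_p$ there are $(p^s-p)/s\ge N$ monic irreducible polynomials of degree $s$. By the Chinese remainder theorem, there are monic $f_1,\dots,f_N\in\mathbf Z[x]$ of degree $s$ which are distinct and irreducible modulo every prime $p\le N$. Put $\chi_\beta=(x-\beta)f_\beta$ and $d=t(s+1)$.

Let $V$ be the dual of the group $\mathbf Z[x]_{\le d}$ of polynomials of degree at most $d$. Let $v$ be the coefficient of $x^d$. Let $E_\beta$ be generated by the $s+1$ coefficients of the remainder modulo $\chi_\beta$. Evaluation on the product of $t$ of the $\chi_\beta$ proves (a).

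The homomorphism
$$\mathbf Z[x]_{\le rd}\to\bigoplus_\beta\mathbf Z[x]/(\chi_\beta)$$
is injective modulo every prime $p$. Indeed, an element of the kernel has degree less than $N$ and is divisible by $N$ pairwise coprime nonconstant polynomials. These are the $f_\beta$ if $p\le N$, and the $x-\beta$ if $p>N$.

The homomorphism is therefore a split injection. So the coefficient of $x^{rd}$ is an integer linear function of the remainders. Apply this to a product $P_1\cdots P_r$ of polynomials of degree at most $d$. It expresses $v(P_1)\cdots v(P_r)$ as a sum over $\beta$ of integer $r$-linear forms in the remainders of the $P_l$ modulo $\chi_\beta$. Expand each form into $(s+1)^r$ monomials and absorb each coefficient into the first factor. This gives (b). ∎

Write $[e]$ for the basis element of the group ring $\mathbf Z[V]$ corresponding to $e\in V$. Let $I$ be the augmentation ideal. Its power $I^r$ is spanned additively by the products $\prod_{l=1}^r([y_l]-[0])$.

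**Lemma 3.2.** *Let $r\ge1$, $\theta>1$ and $\eta>0$. There are a pair $(V,v)$ and a finite family $e_\alpha\in V$, with signs $\varepsilon_\alpha=\pm1$ and weights $\delta_\alpha>0$, such that:*

*(a) $[v]-\sum\varepsilon_\alpha[e_\alpha]\in I^r$;*

*(b) $\sum\delta_\alpha^\theta<\eta$;*

*(c) every subfamily of total weight less than 1 is blind.*

*Proof.* For $r=1$ take $V=\mathbf Z$, $v=1$, and the single element $0$ with a small weight.

Suppose the data are given for $r$. The difference in (a) is a sum of some number $q$ of terms $\pm\prod_{l=1}^r([y_l]-[0])$. Take $(V',v')$ from Lemma 3.1 and pass to $(V\otimes V',v\otimes v')$. Keep the elements $e_\alpha\otimes v'$ with their old signs and weights. The terms of the difference become $\pm\prod([y_l\otimes v']-[0])$.

Modulo $I^{r+1}$, the product $\prod([y_l\otimes e'_l]-[0])$ is multilinear in $e'_1,\dots,e'_r\in V'$. By Lemma 3.1(b), the difference is thus congruent modulo $I^{r+1}$ to a sum of at most $q2^rN(s+1)^r$ terms $\pm[e]$. Each $e$ lies in the image of some $V\otimes E_\beta$. Add these elements to the family, each with weight $1/t$. Then (a) holds for $r+1$.

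The sum in (b) increases by at most $q2^rN(s+1)^rt^{-\theta}$. This tends to zero as $s\to\infty$, so (b) persists for large $s$.

Consider a subfamily of weight less than 1. Its old members are handled by some $\lambda:V\to\mathbf Z$. It has fewer than $t$ new members, and Lemma 3.1(a) gives $\lambda':V'\to\mathbf Z$ annihilating the corresponding $E_\beta$. Then $\lambda\otimes\lambda'$ proves (c). ∎

The second code lives on a graph. Let $G_0$ have $D$ *variable* nodes and $B$ *check* nodes, the latter numbered $b=1,\dots,B$. Join each variable node to the check node $b$ by two edges, labelled $(b,+)$ and $(b,-)$. A finite cover $G$ of $G_0$ inherits these types and labels. If $G$ has $N$ variable nodes, it has $BN/D$ check nodes.

Let $V_G$ be the abelian group with a generator $e_x$ for each variable node $x$, and with the relation
$$\sum_{\text{edges }xw}\pm e_x=0\tag{3.1}$$
for each check node $w$. The signs are those of the labels.

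**Lemma 3.3.** *For every $B\ge1$ there is $D$ with the following property. For every $\gamma$ there are a cover $G$ of girth at least $\gamma$, with $N\ge\gamma$, and a set of variable nodes, called active, such that any family of at most $N/20$ generators of $V_G$ is blind for*
$$v=\sum_{x\ \mathrm{active}}e_x.$$

*Proof.* Choose $D$ with $(2D+1)^{B/D}<2^{1/4}$. Since free groups are residually finite, there are covers with arbitrarily large girth and arbitrarily large $N$.

Homomorphisms $V_G\to\mathbf Z$ are the integer solutions of (3.1). On vectors with entries $0,1$, the left sides of (3.1) take at most $(2D+1)^{BN/D}<2^{N/4}$ joint values. By the pigeonhole principle, any set of at least $N/4$ variable nodes supports a nonzero solution with entries $0,\pm1$.

Fix a set $T$ of at most $N/20$ variable nodes, and let $m=\lceil N/2\rceil$. Choose successively such solutions $\lambda_1,\dots,\lambda_m$ and nodes $x_1,\dots,x_m$, so that $\lambda_l$ vanishes on $T\cup\{x_1,\dots,x_{l-1}\}$ and equals $\pm1$ at $x_l$.

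Make each variable node active independently with probability $1/2$. Fix a prime $p$, and condition on the choices outside $\{x_1,\dots,x_m\}$. The congruences $\lambda_l(v)\equiv0\pmod p$ then allow at most one choice at $x_m,x_{m-1},\dots,x_1$ in turn. So they all hold with probability at most $2^{-m}$.

Since $|\lambda_l(v)|\le N$, only primes $p\le N$ need be considered. Hence the integers $\lambda_l(v)$ have greatest common divisor 1, except with probability at most $N2^{-m}$. When they do, an integer combination of the $\lambda_l$ shows that $T$ is blind.

There are at most $(20e)^{N/20}<2^{0.3N}$ sets $T$. The probability that one of them is not blind is at most $N2^{-0.2N}$, which is less than 1 for large $N$. ∎

## 4. Eilenberg–MacLane bundles and cycles over a low skeleton

In sections 4 and 5 we fix $2\le k\le n-1$ and put $i=n-k$.

**The fundamental class.** Let $\mathcal O=H^n_c(\tilde X;\mathbf Z)$. For a closed manifold this is the orientation system. Orient each $n$-simplex $\sigma$ of $X$ and choose a lift $\tilde\sigma$. Let $\sigma^*\in\mathcal O$ be the class of the cochain dual to $\tilde\sigma$. The relations defining $\mathcal O$ say that
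$$[X]=\sum_\sigma\sigma^*\otimes\tilde\sigma$$
is a cycle with coefficients in $\mathcal O$. For every $\pi$-module $\Lambda$, right exactness of the tensor product gives
$$H^n(X;\Lambda)\cong(\mathcal O\otimes\Lambda)_\pi,\qquad[\zeta]\mapsto\sum_\sigma\sigma^*\otimes \zeta(\tilde\sigma).\tag{4.1}$$
For $a\in\mathcal O$, let $|a|$ be the least number of $\pi$-translates of the elements $\pm\sigma^*$ with sum $a$.

**The bundles.** For a countable abelian group $M$, let $K(M)$ be the realization of the standard simplicial abelian group $K(M,k)$. It is a topological abelian group, and the functor $K$ is additive. Its only cell of dimension less than $k$ is the vertex $0$. For a countable $\pi$-module $M$, form the bundle of groups
$$p:W(M)=(\tilde X\times K(M))/\pi\to X,$$
with zero section $o$. Since $k\ge2$, the map $p$ is an isomorphism on fundamental groups.

The identity of $M$ defines a tautological class $\iota\in H^k(W(M);M)$. It is natural in $M$ and vanishes on the zero section. By obstruction theory, every class in $H^k(X;M)$ equals $s^*\iota$ for some section $s$ (see [20], Chapter VI).

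Let $\pi$ act trivially on $V$. For $e\in V$, the homomorphism $m\mapsto m\otimes e$ induces a map $W(M)\to W(M\otimes V)$. We write $\otimes e$ for its effect on maps, chains and homology classes.

A *geometric cycle* in $W(M)$ consists of a finite complex $Y$ of dimension at most $n$ with a metric, a map $\phi:Y\to W(M)$, and a simplicial $n$-cycle $\sum a_\tau\tau$ of $Y$ with coefficients in $\mathcal O$. Its *mass* is $\sum|a_\tau|\,\mathrm{vol}(\tau)$. Every singular cycle gives such a complex: take its simplices and their iterated faces, identify those which coincide as singular simplices, and subdivide barycentrically twice.

**Definition.** Given $(V,v)$, a geometric cycle in $W(M\otimes V)$ is *$L$-hidden* if

* $p\phi$ is $L$-large, and
* for every compact $S\subset Y$ with $\mathcal H^k(S)<L$ there is $\lambda:V\to\mathbf Z$, with $\lambda(v)=1$, such that $\lambda_*\phi^*\iota\in H^k(Y;M)$ vanishes on $S$.

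The main step of the paper is the following.

**Proposition 4.1.** *Let $h\in H_n(W(M);\mathcal O)$ satisfy $p_*h=0$, and let $L,\epsilon>0$. Then for some $(V,v)$, the class $h\otimes v$ is represented by an $L$-hidden geometric cycle of mass less than $\epsilon$.*

We prove a special case here, and the general case in section 5.

**Lemma 4.2.** *For every $h\in H_n(W(M);\mathcal O)$, the additive map $[e]\mapsto h\otimes e$ on $\mathbf Z[V]$ vanishes on $I^{n+1}$.*

*Proof.* This is a Lusternik–Schnirelmann argument. Represent $h$ by $\phi:Y\to W(M)$ and a simplicial cycle $y$. Pass to the second barycentric subdivision. For $0\le l\le n$, let $U_l$ be the union of the closed stars of the barycentres of the original $l$-simplices. Each $U_l$ is a disjoint union of contractible subcomplexes, and the $U_l$ cover $Y$.

Let $e_0,\dots,e_n\in V$. The map $\phi\otimes e_l$ is homotopic, along the fibres, to a map $\psi_l$ which sends $U_l$ to the zero section. For $J\subset\{0,\dots,n\}$, the fibrewise sum $\psi_J=\sum_{l\in J}\psi_l$ is then homotopic to $\phi\otimes\sum_{l\in J}e_l$.

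On $U_l$ we have $\psi_J=\psi_{J\cup\{l\}}$. Therefore $\sum_J(-1)^{|J|}(\psi_J)_*y$ vanishes, simplex by simplex. So $\prod_l([e_l]-[0])$ is sent to zero. ∎

**Lemma 4.3.** *Proposition 4.1 holds if $h$ comes from $p^{-1}(P')$, where $P'\subset X$ is a subpolyhedron of dimension at most $i-1$.*

*Proof.* Represent $h$ by $\phi:Y\to p^{-1}(P')$. After subdividing and lifting a homotopy, we may assume that $f=p\phi:Y\to P'$ is simplicial. Choose $R$ so that the identity of $(X,R^2g_{st})$ is $L$-large. Give $Y$ the metric
$$g_\rho=R^2f^*g_{st}+\rho^2g_{st}.$$
Then $f$ is $L$-large. Its rank is at most $n-k-1$. So for $\rho\le1$ the mass is at most $C_1\rho^{k+1}$, where $C_1$ does not depend on $\rho$.

Apply Lemma 3.2 with $r=n+1$ and $\theta=(k+1)/k$. For each $\alpha$ take a copy $Y_\alpha$ of $Y$, mapped by $\phi\otimes e_\alpha$, with its cycle multiplied by $\varepsilon_\alpha$. Give it the metric $g_{\rho_\alpha}$, where $\rho_\alpha^k=CL\delta_\alpha$. By Lemma 4.2, the disjoint union of the $Y_\alpha$ represents $h\otimes v$. For small $\eta$, all $\rho_\alpha\le1$ and the total mass is at most $C_1(CL)^\theta\eta<\epsilon$.

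Let $S$ be compact with $\mathcal H^k(S)<L$. The indices with $\mathcal H^k(S\cap Y_\alpha)\ge L\delta_\alpha$ have total weight less than 1. Choose $\lambda$, with $\lambda(v)=1$, annihilating the corresponding $e_\alpha$.

On $Y_\alpha$ the class $\lambda_*\iota$ pulls back to $\lambda(e_\alpha)\phi^*\iota$, which is zero for these indices. For every other index, Lemma 2.1 deforms $S\cap Y_\alpha$ into the $(k-1)$-skeleton. So the class vanishes on all of $S$. ∎

## 5. Construction along a graph of large girth

Let $P$ be the barycentric subdivision of the skeleton $X^{(i)}$, and let $P'$ be the $(i-1)$-skeleton of $P$. Give the barycentre of each $l$-simplex the colour $l$. Then $P'$ is a coloured complex.

**Lemma 5.1.** *Let $h,L,\epsilon$ be as in Proposition 4.1. For some $(V,v)$ there is an $L$-hidden geometric cycle of mass less than $\epsilon$ whose class differs from $h\otimes v$ by a class coming from $p^{-1}(P')$.*

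*Proof.* **Step 1: a representative of $h$.** Take a cellular cycle representing $h$. Its part in the zero section vanishes, because $p_*h=0$ and $\dim X=n$. Every other $n$-cell has fibre dimension at least $k$, and so lies over $X^{(i)}$. Thus $h$ comes from $p^{-1}(X^{(i)})$.

By the Eilenberg–Zilber theorem, the homology of this flat bundle is computed by products of simplices of the base with singular chains of the fibre. In a cycle of this kind, each $i$-simplex is multiplied by a $k$-cycle of the fibre. We have $H_k(K(M);\mathcal O)=\mathcal O\otimes M$. So after adding a boundary, we may assume that each such $k$-cycle is a sum of terms $a\mu$, with $a\in\mathcal O$ and $\mu$ an integer cycle.

Now subdivide the base, and parametrize each $i$-simplex of $P$ by $\Delta$ according to the colours. An $i$-simplex of $X$ becomes a sum of $(i+1)!$ simplices, half with each sign. Pairing them, we represent $h$ by a cycle
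$$z=z'+\sum_{b=1}^Ba_b\,(\sigma_b^+-\sigma_b^-)\times\mu_b.\tag{5.1}$$
Here $z'$ is a sum of product chains over $P'$. The simplices $\sigma_b^\pm:\Delta\to P$ lie in a common simplex $\sigma_b$ of $X$. A lift of $\sigma_b$ to $\tilde X$ trivializes the bundles and $\mathcal O$ over it. We may assume $B\ge1$.

**Step 2: the base.** Take $D$, $G$, $V=V_G$ and $v$ from Lemma 3.3, with $\gamma$ large. The constants $C_2,C_3,C_4$ below do not depend on $\gamma$ or $G$. Form the complex $Q$ of Lemma 2.2 from the following data.

* An active node carries $P'$. The edge labelled $(b,\pm)$ is attached by $\sigma_b^\pm|_{\partial\Delta}$.
* An inactive variable node carries $B$ disjoint copies of $\partial\Delta$. Both edges $(b,\pm)$ are attached by the identity to the $b$-th copy.
* A check node carries $\partial\Delta$. All its edges are attached by the identity.

Define $f:Q\to P$ as follows. On each copy of $P'$ it is the inclusion. On the neck labelled $(b,\pm)$ at an active node, it is the linear homotopy in $\sigma_b$ from $\sigma_b^\pm|_{\partial\Delta}$ to the barycentre of $\sigma_b$. All remaining pieces with index $b$ are sent to that barycentre.

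Choose $R\ge1$ with $cR>L$. By Lemma 2.2, the map $f$ is $L$-large for the metric $R^2g_Q$.

**Step 3: the cycle.** Let $V_*$ have generators $e_1^\pm,\dots,e_D^\pm$ and the single relation $\sum_l(e_l^+-e_l^-)=0$. The cycle $\sum_l(\mu_b\otimes e_l^+-\mu_b\otimes e_l^-)$ represents zero in $H_k(K(M\otimes V_*))=M\otimes V_*$. Fix a chain $\beta_b$ which it bounds, independently of $G$.

A check node $w$ of type $b$ gives a homomorphism $V_*\to V$, by (3.1). Let $\beta_w$ be the image of $\beta_b$, so that
$$\partial\beta_w=\sum_{\text{edges }xw}\pm\mu_b\otimes e_x.$$
Let $\nu_{xw}$ be the fundamental chain of the neck of the edge $xw$. Orient it so that its boundary is the cycle $\partial\Delta$ at $x$ minus the cycle $(\partial\Delta)_w$ at $w$. In the bundle $f^*W(M\otimes V)$ put
$$\xi=\sum_{x\ \rm active}z'\otimes e_x+\sum_{\text{edges }xw}\pm a_b\,\nu_{xw}\times(\mu_b\otimes e_x)+(-1)^{i-1}\sum_wa_b\,(\partial\Delta)_w\times\beta_w.\tag{5.2}$$
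The term $z'\otimes e_x$ lies over the copy of $P'$ at $x$. In the other terms, $b$ and the sign are read from the label, and we use the trivialization over $\sigma_b$.

The chain $\xi$ is a cycle. At an active node the boundary terms cancel because $\partial z=0$. At an inactive node the necks $(b,+)$ and $(b,-)$ cancel each other. At a check node the terms cancel by the choice of $\beta_w$.

Map $\xi$ to $W(M\otimes V)$, and work in the homology of the pair $(p^{-1}P,p^{-1}P')$. Only the necks at active nodes contribute. The image in $P$ of such a neck is the cone on $\partial\sigma_b^\pm$ from a vertex of $P'$. Since $\sigma_b$ is contractible, this cone is homologous to $\sigma_b^\pm$ in $(\sigma_b,\sigma_b\cap P')$. Moreover, $\sum_{x\ \rm active}\mu_b\otimes e_x$ is homologous to $\mu_b\otimes v$.

By (5.1), the cycles $\xi$ and $z\otimes v$ therefore have the same relative class. So their difference comes from $p^{-1}(P')$.

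**Step 4: the mass.** Expand the products in (5.2) into singular simplices by the shuffle formula. Let $\phi:Y\to W(M\otimes V)$ be the complex obtained from this singular cycle of $f^*W(M\otimes V)$ as in section 4. The norms of its coefficients sum to at most $C_2N$. The projection $q:Y\to Q$ sends each simplex affinely into a cell of $Q$. Give $Y$ the metric
$$R^2q^*g_Q+\rho^2g_{st},\qquad\rho^k=\frac{40DCL}{N}.\tag{5.3}$$
Then $p\phi=fq$ is $L$-large.

Consider $q$ on one $n$-simplex, with the metrics $g_{st}$ and $g_Q$. Its singular values are bounded in terms of $n$, and at most $i$ of them are nonzero. The only $i$-cells of $Q$ lie in necks, and they have volume at most $1/\gamma$. So the product of the $i$ largest singular values is at most $\mathrm{const}/\gamma$.

For $\rho\le1$, the simplex therefore has volume at most $C_3\rho^k(1/\gamma+\rho)$ in the metric (5.3). The mass is at most
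$$C_2C_3N\rho^k(1/\gamma+\rho)=C_4(1/\gamma+\rho).$$
Since $N\ge\gamma$, this tends to zero as $\gamma\to\infty$.

**Step 5: the cycle is hidden.** Let $S\subset Y$ be compact with $\mathcal H^k(S)<L$. By Lemma 2.1, $S$ deforms into $Y^{(k-1)}\cup T$, where $T$ is a union of at most $CL\rho^{-k}=N/(40D)$ closed $k$-simplices.

Each term of (5.2) involves at most $2D$ generators $e_x$. So $\phi(T)$ lies in the image of $W(M\otimes V')$, for a subgroup $V'$ spanned by at most $N/20$ generators. Lemma 3.3 gives $\lambda$ with $\lambda(v)=1$ and $\lambda(V')=0$.

The induced map to $W(M)$ sends $\phi(T)$ to the zero section. Hence $\lambda_*\phi^*\iota$ vanishes on $T$. By (2.1) it vanishes on $Y^{(k-1)}\cup T$, and so on $S$. ∎

*Proof of Proposition 4.1.* Lemma 5.1 gives $(V_1,v_1)$ and a cycle $Y_1$ of mass less than $\epsilon/2$. Apply Lemma 4.3 to the module $M\otimes V_1$ and the class $h\otimes v_1-[Y_1]$. It gives $(V_2,v_2)$ and a cycle $Y_2$ of mass less than $\epsilon/2$.

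Put $V=V_1\otimes V_2$ and $v=v_1\otimes v_2$. The disjoint union of $Y_1\otimes v_2$ and $Y_2$ represents $h\otimes v$, and its projection to $X$ is $L$-large. Given $S$ with $\mathcal H^k(S)<L$, choose $\lambda_1$ for $S\cap Y_1$ and $\lambda_2$ for $S\cap Y_2$. Then $\lambda_1\otimes\lambda_2$ works on both parts. ∎

## 6. Pulling back the metric

**Lemma 6.1.** *Let $s$ be a section of $W=W(M)$. Suppose that $s_*[X]$ is represented by a geometric cycle $(Y,\phi,\sum a_\tau\tau)$. Then there are*

* *a finite complex $Z$, obtained from $Y$ by adding simplices of dimension less than $n$,*
* *an extension $\phi:Z\to W$, and*
* *a piecewise linear map $\Phi:X\to Z$ with $\phi\Phi\simeq s$,*

*with the following property. For each $\tau$, the map $\Phi$ sends $|a_\tau|$ small simplices of $X$ affinely onto $\tau$, and it sends the rest of $X$ into $Z^{(n-1)}$.*

*Proof.* Attach cells of dimension at most $n-1$ to $Y$, as simplicial mapping cones, until the map to $W$ is $(n-1)$-connected. Call the result $\hat Z$; it may be infinite. Let $Z_0$ be its $(n-1)$-skeleton. Using a mapping cylinder, regard $\hat Z$ as a subspace of $W$.

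The pair $(W,Z_0)$ is $(n-1)$-connected. Since $n\ge3$, both spaces have fundamental group $\pi$. Put $\Lambda=\pi_n(W,Z_0)$. The relative Hurewicz theorem for the universal covers, together with (4.1), gives
$$H_n(W,Z_0;\mathcal O)=(\mathcal O\otimes\Lambda)_\pi=H^n(X;\Lambda).$$

Deform $s$ so that $s(X^{(n-1)})\subset Z_0$. Its restrictions to the $n$-simplices define a cochain $\zeta$ with values in $\Lambda$. The class of $\zeta$ corresponds to $s_*[X]=\sum a_\tau\otimes[\tau]$.

Write each $a_\tau$ as a sum of $|a_\tau|$ translates of elements $\pm\sigma^*$. By (4.1), $\zeta$ is cohomologous to a cochain $\zeta'$ whose values are sums of translates of the elements $\pm[\tau]$, with $\tau$ occurring $|a_\tau|$ times in all.

A homotopy of $s$ fixed on $X^{(n-2)}$ can have arbitrarily prescribed tracks in $\Lambda$ on the $(n-1)$-simplices. It changes $\zeta$ by the corresponding coboundary. So we may assume $\zeta=\zeta'$.

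On each $n$-simplex, $s$ is now homotopic relative to the boundary to a map which sends disjoint small simplices affinely onto the prescribed $\tau$, and the rest into $Z_0$. Relative simplicial approximation in $Z_0$ makes this map piecewise linear. Take for $Z$ a finite subcomplex containing $Y$ and the image. ∎

**Lemma 6.2.** *Let $Y\subset Z$ be finite complexes of dimension at most $n$, and let $L>0$. Every metric $g_Y$ on $Y$ extends to a metric $g_Z$ on $Z$ with the following properties.*

*(a) A loop of length $\ell\le L$ is either contractible, or freely homotopic to a loop in $Y$ of length at most $\ell$.*

*(b) Let $2\le j\le n-1$, and let $S\subset Z$ be compact with $\mathcal H^j(S)<L$. Then there is a compact $S'\subset Y$, with $\mathcal H^j(S')\le C\mathcal H^j(S)$, such that every class in $H^j(Z)$ which vanishes on $S'$ vanishes on $S$. This holds for all local coefficients.*

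*Proof.* Subdivide so that $Y$ is a full subcomplex and $g_Y$ is smooth on its simplices. Let $x_w$ be the barycentric coordinates, and put $t=\sum_{w\notin Y}x_w$. Let $r:\{t<1\}\to Y$ be the usual deformation retraction.

In the barycentric subdivision $Z_1$, let $U$ be the union of the closed simplices which meet $Y$. Let $U'$ be the union of those which miss $Y$. Then $t<1$ on $U$ and $t>0$ on $U'$.

Choose smooth nonnegative functions $\chi(t)$ and $\psi(t)$ as follows. The function $\chi$ equals 1 on $U$ and vanishes near $t=1$. The function $\psi$ equals 1 near $U'$ and vanishes exactly at $t=0$. With $g_{st}$ referring to $Z_1$, put
$$g_Z=\chi\,r^*g_Y+R^2\psi\,g_{st}+\sum_{w\notin Y}dx_w^2.$$
This is a metric extending $g_Y$, and $r|_U$ is short. For large $R$, the restriction of $r$ to $U\cap U'$ is also short for $R^2g_{st}$.

A loop contained in $U$ is handled by $r$. Any other loop meets $U'$. If its length is at most $L$ and $R$ is large, it lies in an open star and is contractible. This proves (a).

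For (b), assume also that $R\ge1$ and $R^2>CL$. Apply Lemma 2.1 to the pair $(Z_1,U)$ with the metric $R^2g_{st}$, which $g_Z$ dominates outside $U$. We get
$$F(S)\subset T\cup Z_1^{(j-1)},\qquad\text{where }T=(F(S)\cap U)\cup U^{(j-1)}.$$
Put $S'=r(T)$. Since $F(S\setminus U)\subset U'$, we have
$$\mathcal H^j(S')\le\mathcal H^j(S\cap U)+C\mathcal H^j(S\setminus U)\le C\mathcal H^j(S).$$
A class which vanishes on $S'$ vanishes on $T$, because $r$ is homotopic to the inclusion. By (2.1) it vanishes on $T\cup Z_1^{(j-1)}$, and hence on $S$. ∎

For a metric $g$ on $X$, let $\omega_j(g)$ be the infimum of $\mathcal H^j(S)$ over compact sets $S$ with $u_j|_S\ne0$.

**Proposition 6.3.** *Let $g$ be a metric on $X$, let $2\le k\le n-1$, and let $L,\epsilon>0$. There is a metric $g'$ such that:*

*(a) $\mathrm{vol}(g')\le\mathrm{vol}(g)+\epsilon$;*

*(b) every loop of $g'$-length $\ell\le L$ is freely homotopic to a loop of $g$-length at most $\ell$;*

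*(c) $\omega_j(g')\ge\min(L,\omega_j(g))/C$ for $2\le j\le n-1$;*

*(d) $\omega_k(g')\ge L/C$.*

*Proof.* Choose a section $s$ of $W(M_k)$ with $s^*\iota=u_k$. Apply Proposition 4.1 to $h=s_*[X]-o_*[X]$. We obtain $(V,v)$ and an $L$-hidden cycle $Y_0$ of mass less than $\epsilon/2$.

Let $Y$ be the disjoint union of $Y_0$ and $(X,g)$, the latter mapped by the zero section. Then $Y$ represents $(s\otimes v)_*[X]$, and its mass is less than $\mathrm{vol}(g)+\epsilon/2$. Take $Z$, $\phi$, $\Phi$ and $g_Z$ from Lemmas 6.1 and 6.2, and put
$$g'=\Phi^*g_Z+\eta g.$$
The map $\Phi$ is short. As $\eta\to0$, the volume of $g'$ tends to the mass of $Y$. This gives (a) for small $\eta>0$.

The composition $p\phi\Phi$ is homotopic to the identity. The map $p\phi$ is the identity on the copy of $X$, and it is $L$-large on $Y_0$. So (b) follows from Lemma 6.2(a).

For (c), let $S\subset X$ be compact with $\mathcal H^j(S)<\min(L,\omega_j(g))/C$ for $g'$. Lemma 6.2(b), applied to $\Phi(S)$, gives $S'\subset Y$ of measure less than $\min(L,\omega_j(g))$. The class $(p\phi)^*u_j$ vanishes on both $S'\cap X$ and $S'\cap Y_0$. Hence it vanishes on $\Phi(S)$, and $u_j|_S=0$.

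For (d), let $\mathcal H^k(S)<L/C$. The corresponding set $S'$ has measure less than $L$. Choose $\lambda$, with $\lambda(v)=1$, so that $\lambda_*\phi^*\iota$ vanishes on $S'\cap Y_0$. This class also vanishes on the copy of $X$, which is mapped to the zero section. Hence it vanishes on $\Phi(S)$. Since $\phi\Phi\simeq s\otimes v$, its pullback by $\Phi$ is
$$\lambda_*(s\otimes v)^*\iota=\lambda(v)\,u_k=u_k.$$
Thus $u_k|_S=0$. ∎

*Proof of Theorem 1.* In the manifold case, fix a smooth triangulation. Starting from $g_0$, apply Proposition 6.3 for $k=2,\dots,n-1$ in turn, with the parameters $C^nL$ and $\epsilon/n$. The final metric satisfies (ii), satisfies (i) strictly, and has $\omega_k\ge L$ for all $2\le k\le n-1$.

For a manifold we smooth this metric as in [5], section 6. Choose a smooth metric which dominates it. Interpolate between the two by a cutoff function which equals 1 near the $(n-1)$-skeleton of the subdivision and has support of small measure. No tangent vector becomes shorter, and the volume increases as little as we wish.

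Statement (iii) follows from (2.2). The bound on the systole follows because the support of a cycle in (1.1) has measure at most $\sum_l\mathrm{vol}_k(\sigma_l)$.

For $k\ge3$, the Hurewicz theorem identifies $M_k$ with $\pi_k(X,X^{(k-1)})$. The pullback of $u_k$ is then the only obstruction to deforming a map of a $k$-complex into $X^{(k-1)}$.

Now let $k=2$ and let $X$ be simply connected. Then $H_2(X)=\pi_2(X)$ is a direct summand of $M_2$, since the quotient is a subgroup of the free abelian group $C_1(X)$. A retraction $M_2\to\pi_2(X)$ sends $u_2$ to the class in $H^2(X;\pi_2(X))$ whose pullback classifies maps of 2-complexes into $X$. This proves (iv). ∎

*Proof of Theorem 2.* Scale $g_0$ so that $\pi\mathrm{sys}_1(g_0)\ge1$. Let $g_m$ be given by Theorem 1 with $\epsilon=1$ and $L=m$. The volumes are bounded, $\pi\mathrm{sys}_1(g_m)\ge1$, and the systoles of dimensions $2,\dots,n-1$ are at least $m$.

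It remains to check that $\mathrm{sys}_1(g_m;A)\ge1$. The simplices of a 1-cycle form a graph mapped to $X$. If their total length is less than 1, every circuit of this graph is contractible in $X$. The map is then nullhomotopic on each component, and the cycle bounds. ∎

*Proof of Theorem 3.* Apply Theorem 1 to a metric $g_0$ of small volume, with small $\epsilon$ and $L=1$. ∎

**Example 6.4.** By Theorem 2, $\mathbf RP^3$ is $(1,2)$-free modulo 2. By Theorem 3, the volume of $\mathbf RP^n$ bounds none of its mod 2 systoles of dimensions $2,\dots,n-1$. Theorem 1(iv), applied to a small metric on $\mathbf CP^2$ with $L=2$, answers Freedman's question.

**Remark 6.5.** The construction gives no control of curvature or injectivity radius. Under bounded local geometry, H. Alpert, A. Balitskiy and L. Guth [1] proved that $\mathrm{sys}_1\,\mathrm{sys}_{n-1}\le \mathrm{Const}(n,\epsilon)\,\mathrm{vol}^{1+\epsilon}$ modulo 2. They asked whether the hypothesis $\mathrm{sys}_1\ge2$ alone would suffice. Theorem 1 shows that it does not, even on $\mathbf RP^n$.

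**Remark 6.6.** For $k=2$ and nontrivial fundamental group, we have proved the homological statement (iii) for all local coefficients. We have not proved that 2-complexes of small area deform into the 1-skeleton. That obstruction involves the group $\pi_2(X,X^{(1)})$, which is in general nonabelian, and our codes do not apply to it.
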